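\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\calO}{\mathcal{O}}
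\newcommand{\calH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\kk}{\mathrm{k}}

\title[A local-global principle at the residue characteristic]
{Wild symbols and a local-global principle for Galois cohomology over arithmetic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be the function field of a curve over a complete discretely valued field, or the
fraction field of a two-dimensional excellent henselian local domain. We show that for
$n\geq 2$ and every $m$ invertible in $F$, the group $\HH^n(F,\mu_m^{\otimes(n-1)})$
satisfies the local-global principle with respect to divisorial valuations. The new case is
that of mixed characteristic $(0,p)$ with $p$ dividing $m$. We make no assumption on the
residue field or on the type of reduction. The main step is a Newton polyhedron argument for
Milnor symbols over ramified regular local rings. As applications, we obtain local-global
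principles for Witt classes, reduced norms and torsors under quasi-split exceptional groups
other than $E_8$, in every residue characteristic.
\end{abstract}

\maketitle

\section{Introduction}
{\let\thefootnote\relax\footnotetext{\textbf{2020 Mathematics Subject Classification:}
Primary: 12G05, 14H25. Secondary: 19D45, 11E72.\newline
\textbf{Key words and phrases:} Galois cohomology, local-global, patching, Milnor
$K$-theory, wild ramification.}}

By the theorem of Albert, Brauer, Hasse and Noether, a Brauer class over a number field is
determined by its localizations. For a field $F$ of higher dimension, the natural substitutes
for the $m$-torsion of the Brauer group are the groups $\HH^n(F,\Z/m(n-1))$, where
$\Z/m(r)=\mu_m^{\otimes r}$. One asks whether a class in such a group is zero as soon as it
is zero in the completions of $F$ at its discrete valuations.

Suppose that $F$ is the function field of a curve over a complete discretely valued field
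with residue field $k$. For $n=1$ the answer is negative in general, because loops in the
reduction graph produce counterexamples. For $n=2$ it is positive, as a consequence of
Grothendieck's results on the Brauer group (cf.\ \cite{CTPS}). For $n=3$ and finite $k$, Kato
gave a positive answer in \cite[Proposition 5.2]{Kato86}.

Harbater, Hartmann and Krashen took up the question for arbitrary $k$ and all $n\geq 2$. In
\cite[Theorem 3.3.6]{HHK}, they use patching to answer it in equal characteristic, for $m$
invertible in $k$. Hu \cite{Hu} found a second proof, which also covers fraction fields of
two-dimensional henselian local rings. Both proofs depend on Gersten's conjecture for
\'etale cohomology. Sakagaito \cite{Sak20} proved the required case of that conjecture in
mixed characteristic, again for $m$ invertible in $k$.

This leaves the case in which $F$ has characteristic $0$ and $m$ is divisible by
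$p=\chara(k)$. Here there are results of Gersten type for smooth and semistable models (cf.\
\cite{Sak24}), which rest on the computation of $p$-adic vanishing cycles by Bloch and Kato
\cite{BK} and Hyodo \cite{Hyodo}. One cannot reduce to such models, since semistable
reduction may require an extension of degree divisible by $p$. To our knowledge, the general
case has remained open for every $n\geq 3$. Our main result settles it.

\begin{thmx}[cf.\ Theorem \ref{main}]
Let $F$ be either
\begin{itemize}
\item a function field in one variable over the fraction field of an excellent henselian
discrete valuation ring, or
\item the fraction field of an excellent henselian local domain of dimension two.
\end{itemize}
Let $\Omega_F$ be its set of divisorial valuations. For every $n\geq 2$ and every $m$
invertible in $F$, the map
\[
\HH^n(F,\Z/m(n-1))\longrightarrow \prod_{v\in\Omega_F}\HH^n(F_v,\Z/m(n-1))
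\]
is injective.
\end{thmx}

The residue field may be imperfect, even of infinite $p$-rank, and the components of the
closed fiber of a regular model may have any multiplicities. Note that $\Omega_F$ contains
the prime divisors of all regular models of $F$. When $m$ is invertible in $k$, the results
quoted above need only the divisors of one regular model. We do not prove this refinement
for $p\mid m$, nor do we prove Gersten's conjecture.

A Mayer-Vietoris argument shows that a class is zero if it vanishes in the henselizations of
$F$ at \emph{all} valuations centered on a model. The difficulty is to pass from divisorial
valuations to the others. Their henselizations can have dense value group and extensions
with defect, so that the Bloch-Kato description of $p$-torsion cohomology does not apply to
them. The next result, which holds in any dimension, allows us to avoid computing with these
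fields.

\begin{thmx}[cf.\ Theorem \ref{local} and Corollary \ref{rankone}]
Let $R$ be a regular local ring with regular parameters $t_1,\dots,t_d$ and fraction field
$E$. Let $\ell\neq\chara(E)$ be a prime with $\mu_\ell\subset E$ that is a unit in
$R[1/t_1\cdots t_d]$. Let $\xi\in K^M_n(E)/\ell$ be a sum of symbols whose entries are units
in $R[1/t_1\cdots t_d]$. If $\xi$ vanishes in the completion of $E$ at every monomial
valuation with positive integer weights, then it vanishes in the henselization of $E$ at
every valuation of rank one dominating $R$.
\end{thmx}

To prove this, we attach a Newton polyhedron to a presentation of $\xi$. Each vertex is the
leading exponent for some monomial valuation. The vanishing of $\xi$ at that valuation forces
a logarithmic differential form to be closed, and this lets us remove the vertex by Steinberg
relations that hold over $R$ itself. The symbol identities that we use are versions in several
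variables of those in \cite[Section 4]{BK}. Filtrations of Milnor $K$-theory by normal
crossing divisors also appear, in equal characteristic, in the work of R\"ulling and Saito
\cite{RS}.

As in \cite{CTPS} and \cite{HHK}, cohomological invariants turn Theorem A into statements
about quadratic forms and torsors.

\begin{corx}[cf.\ Corollaries \ref{witt} and \ref{torsors}]
Let $F$ be as in Theorem A, of characteristic $0$ and of any residue characteristic.
\begin{itemize}
\item The map $I^2(F)\to\prod_{v\in\Omega_F}W(F_v)$ is injective.
\item The map $\HH^1(F,H)\to\prod_{v\in\Omega_F}\HH^1(F_v,H)$ has trivial kernel if
$H=\SL_1(D)$ for a central simple algebra $D$ of squarefree index, or if $H$ is quasi-split,
simply connected and absolutely almost simple of type $G_2$, $F_4$, $E_6$ or $E_7$.
\end{itemize}
\end{corx}

We proceed as follows. In the second section, we fix the geometric setting and prove the
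local-global principle with respect to all valuations. In the third section, we study symbols
over an arbitrary regular local ring and prove Theorem B. In the fourth section, we return to
dimension two, prove Theorem A and deduce the applications. The appendix states the results
of Bloch and Kato on complete discretely valued fields in the form in which we use them.

\section{Patching and Valuations}

\subsection{Models and divisorial valuations}\label{setting}

Let $B$ be an excellent henselian local domain. In this section and in Section
\ref{curves}, $F$ denotes a field of one of the following two kinds.
\begin{enumerate}
\item $B$ is a discrete valuation ring and $F$ is finitely generated of transcendence degree
one over $\Frac(B)$.
\item $B$ has dimension two and $F=\Frac(B)$.
\end{enumerate}
A finite extension of $F$ is again of the same kind. In the second case, one replaces $B$ by
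its normalization in that extension.

\begin{defn}
A \emph{model} of $F$ is a regular integral projective $B$-scheme $\XX$ with function field
$F$. A discrete valuation of $F$ is \emph{divisorial} if it is defined by a point of
codimension one on some model. We write $\Omega_F$ for the set of divisorial valuations and
$F_v$ for the completion of $F$ at $v$.
\end{defn}

A model has dimension two, and its reduced closed fiber $X$ has dimension at most one. We
will use the following consequences of resolution of singularities for excellent surfaces
(cf.\ \cite{Lipman} and \cite[Sections 8.3 and 9.2]{Liu}). Every integral projective
$B$-scheme with function field $F$ is dominated by a model, so the models form a cofiltered
system. Given finitely many elements of $F^\times$, there is a model on which their divisors
are supported on a divisor with strict normal crossings. If $F'/F$ is finite, then every
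valuation in $\Omega_{F'}$ restricts to one in $\Omega_F$.

For a valuation ring $V$ of $F$, let $F^h_V$ denote the fraction field of its henselization
$V^h$. If $V$ is discrete, then $F_V^h$ has the same absolute Galois group as its completion.

Throughout the paper we use the norm residue theorem of Rost and Voevodsky \cite{Voe}: if $m$
is invertible in a field $L$, then $K^M_r(L)/m\to\HH^r(L,\Z/m(r))$ is an isomorphism for all
$r\geq 0$.

\subsection{A Mayer-Vietoris argument on the closed fiber}

Fix a model $\XX$. For a point $P\in X$, closed or not, set
\[
F_P=\Frac(\calO^h_{\XX,P})=\calO^h_{\XX,P}\otimes_{\calO_{\XX,P}}F.
\]
If $P$ is closed, a \emph{branch} at $P$ is a height one prime $b$ of $\calO^h_{\XX,P}$ that
contains the ideal of $X$. There are finitely many branches at $P$. Let $F_b$ denote the
henselization of $F_P$ at $b$.

For $m$ invertible in the residue field, statements of the following kind are proved in
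\cite{HHK} by patching and in \cite{Hu}, following an idea of S.~Saito, by \'etale
cohomology. We include a proof to make clear that $m$ only has to be invertible in $F$.

\begin{proposition}\label{points}
Let $n\geq 2$, let $m$ be invertible in $F$ and put $M=\Z/m(n-1)$. Then
\[
\HH^n(F,M)\longrightarrow\prod_{P\in X}\HH^n(F_P,M)
\]
is injective.
\end{proposition}

\begin{proof}
Let $j\colon\Spec(F)\to\XX$ and $i\colon X\to\XX$ be the natural maps, and let $\alpha$ be
the morphism from the \'etale site of $X$ to its Nisnevich site. Put
$\mathcal{K}=R\alpha_*i^*Rj_*M$ and write $\calH^q$ for its cohomology sheaves. Proper base
change over the henselian ring $B$ holds for all torsion coefficients. It gives
\[
\HH^n(F,M)=\HH^n_{\text{\'et}}(\XX,Rj_*M)=\HH^n_{\mathrm{Nis}}(X,\mathcal{K}).
\]
The \'etale cohomology of a henselian local scheme is that of its closed point. Hence the
value of $\calH^q$ on $\Spec(\calO^h_{X,P})$ is $\HH^q(F_P,M)$. For the same reason, if $P$
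is closed, its value on $\Spec(\calO^h_{X,P})\setminus\{P\}$ is $\bigoplus_b\HH^q(F_b,M)$,
where $b$ runs through the branches at $P$.

The Nisnevich cohomological dimension of $X$ is at most one, so there is an exact sequence
\[
0\to\HH^1_{\mathrm{Nis}}(X,\calH^{n-1})\to\HH^n(F,M)\to\HH^0_{\mathrm{Nis}}(X,\calH^n).
\]
The group on the right injects into $\prod_{P\in X}\HH^n(F_P,M)$. It remains to show that the
group on the left is zero.

Fields have no higher Nisnevich cohomology. Thus every class in
$\HH^1_{\mathrm{Nis}}(X,\calH^{n-1})$ is supported at finitely many closed points. By
excision, the first cohomology group with support in a closed point $P$ is the cokernel of
\begin{equation}\label{branches}
\HH^{n-1}(F_P,M)\longrightarrow\bigoplus_b\HH^{n-1}(F_b,M).
\end{equation}
Since $m$ is invertible in $F$, the subgroup of $m$-th powers is open in $F_b^\times$. By
weak approximation, $F_P^\times\to\prod_bF_b^\times/F_b^{\times m}$ is therefore surjective.
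The target of \eqref{branches} is generated by symbols of length $n-1\geq 1$ placed at a
single branch. We lift such a symbol by choosing entries in $F_P^\times$ that have the given
classes at this branch and are $m$-th powers at the others. So \eqref{branches} is
surjective.
\end{proof}

\subsection{A local-global principle with respect to all valuations}

\begin{proposition}\label{allval}
Let $n$ and $M$ be as in Proposition \ref{points}. If $\xi\in\HH^n(F,M)$ vanishes over
$F_V^h$ for every valuation ring $V$ of $F$ with $B\subset V\neq F$, then $\xi=0$.
\end{proposition}

\begin{proof}
For a model $\XX$, let $Z(\XX)$ be the set of $P\in X$ such that $\xi$ is nonzero over $F_P$.
We claim that this set is finite. Let $\eta$ be the generic point of a one-dimensional
component of $X$. By assumption, $\xi$ vanishes over $F_\eta$. So it vanishes on the generic
fiber of an \'etale $\XX$-scheme $\mathcal{U}$ that has a point above $\eta$ with trivial
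residue field extension. This point extends to a section of $\mathcal{U}$ over a dense open
subset of $\overline{\{\eta\}}$. For every $P$ in that subset,
$\Spec(\calO^h_{\XX,P})\to\XX$ factors through $\mathcal{U}$, and so $P\notin Z(\XX)$. This
proves the claim.

A morphism of models $\XX'\to\XX$ maps $Z(\XX')$ into $Z(\XX)$. Suppose that all these finite
sets are nonempty. Then there is a compatible family of points $P_\XX\in Z(\XX)$. Every
element of $F$ defines a morphism to $\mathbb{P}^1_B$ on some model, so the union $V$ of the
rings $\calO_{\XX,P_\XX}$ is a valuation ring of $F$. It dominates $B$. As henselization
commutes with filtered colimits of local rings, $F^h_V$ is the colimit of the fields
$F_{P_\XX}$. Thus $\xi$ is nonzero over $F^h_V$, contrary to the assumption.

Hence $Z(\XX)$ is empty for some model, and Proposition \ref{points} gives $\xi=0$.
\end{proof}

\section{Symbols over Regular Local Rings}

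\subsection{Generalities}\label{general}

In this section, $R$ is a henselian regular local ring of dimension $d\geq 1$ with maximal
ideal $\mm=(t_1,\dots,t_d)$, residue field $k$ and fraction field $E$. For $\gamma\in\Z^d$
we write $t^\gamma=\prod_it_i^{\gamma_i}$ and $|\gamma|=\sum_i\gamma_i$. We let $\N$ contain
$0$ and denote the standard basis of $\Z^d$ by $e_1,\dots,e_d$. Put
\[
G=R[1/t_1\cdots t_d]^\times=\{ut^\gamma\mid u\in R^\times,\ \gamma\in\Z^d\}.
\]
Fix a prime $\ell$ such that $\ell\in G$ and $\mu_\ell\subset E$. In particular,
$\ell\neq\chara(E)$. For a field $L$ write $\kk_r(L)=K^M_r(L)/\ell$, and fix $n\geq 1$.

\begin{defn}
Let $S\subset\kk_n(E)$ be the subgroup generated by the symbols $\{g_1,\dots,g_n\}$ with
$g_i\in G$. For an ideal $I\subset\mm$, let $U(I)\subset S$ be the subgroup generated by the
symbols $\{1+x,g_2,\dots,g_n\}$ with $x\in I$ and $g_i\in G$. For
$\gamma\in\N^d\setminus\{0\}$, put
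\[
U_\gamma=U(t^\gamma R),\qquad U_\gamma^+=U(t^\gamma\mm).
\]
\end{defn}

The identity $1+x+y=(1+x)(1+y/(1+x))$ shows that $U(I+J)=U(I)+U(J)$. In particular,
$U_\gamma^+=\sum_iU_{\gamma+e_i}$.

A \emph{weight} is a vector $w\in\Z_{>0}^d$ whose entries have greatest common divisor $1$.
The ideals $(t^\gamma\mid w\cdot\gamma\geq j)$ define a filtration of $R$ whose associated
graded ring is a polynomial ring over $k$. Hence they define a discrete valuation $v_w$ of
$E$ with $v_w(t^\gamma)=w\cdot\gamma$, the \emph{monomial valuation} of weight $w$. Let $E_w$
be the completion of $E$ at $v_w$.

Given $w$, we choose a basis $z_1,\dots,z_d$ of the group of Laurent monomials in
$t_1,\dots,t_d$ such that $v_w(z_i)=0$ for $i<d$ and $v_w(z_d)=1$. Then $\pi=z_d$ is a
uniformizer of $E_w$, and the residue field of $E_w$ is the rational function field
\[
\kappa=k(\bar z_1,\dots,\bar z_{d-1}).
\]
We write $U^j\kk_n(E_w)$ for the filtration recalled in Appendix \ref{appendix}. The image of
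$U_\gamma$ in $\kk_n(E_w)$ lies in $U^{w\cdot\gamma}\kk_n(E_w)$.

We first treat the tame part of a class.

\begin{lemma}\label{tame}
If $\xi\in S$ vanishes in $\kk_n(E_w)$ for some weight $w$, then $\xi\in U(\mm)$.
\end{lemma}

\begin{proof}
For $I\subset\{1,\dots,d\}$, let $z_I$ be the increasing sequence of the $z_i$ with $i\in I$.
Consider the map
\[
\bigoplus_{|I|\leq n}\kk_{n-|I|}(k)\longrightarrow S/U(\mm),\qquad
\{\bar u_1,\dots,\bar u_r\}\longmapsto\{u_1,\dots,u_r,z_I\}.
\]
It is well defined: two lifts of an element of $k^\times$ differ by a factor in $1+\mm$, and
if $\bar u\neq 0,1$, then $u$ and $1-u$ are both units. It is surjective because
$\{z_i,z_i\}=\{-1,z_i\}$. Its composite with the map to $\kk_n(E_w)/U^1\kk_n(E_w)$ is
injective, by Theorem \ref{BK}(1) and repeated use of Lemma \ref{rational}(1). Hence
$S/U(\mm)$ injects into $\kk_n(E_w)/U^1\kk_n(E_w)$.
\end{proof}

\subsection{Symbols and logarithmic forms}

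In this subsection, assume that $\ell=p=\chara(k)$. Then $E$ has characteristic $0$. Choose a
primitive $p$-th root of unity $\zeta\in R$ and put $\lambda=\zeta-1$. As $\lambda^{p-1}/p$
is a unit, $\lambda$ lies in $G\cap\mm$. So $\lambda R=t^\varepsilon R$ for some
$\varepsilon\in\N^d\setminus\{0\}$. We set
\[
c=p\varepsilon,\qquad\text{so that}\qquad \lambda^pR=t^cR\quad\text{and}\quad
pR=t^{(p-1)\varepsilon}R.
\]

Let $\Omega^1_k$ be the module of absolute differentials of $k$. Define
\[
\Lambda^1=\Omega^1_k\oplus\bigoplus_{i=1}^dk\dlog t_i,\qquad
\Lambda^r=\textstyle\bigwedge_k^r\Lambda^1,
\]
where the $\dlog t_i$ are formal symbols. There is a homomorphism
$\dlog\colon G\to\Lambda^1$ sending $ut^\gamma$ to $d\bar u/\bar u+\sum_i\gamma_i\dlog t_i$.
For a sequence $\mathbf{g}=(g_1,\dots,g_r)$ in $G$, write
$\dlog\mathbf{g}=\dlog g_1\wedge\dots\wedge\dlog g_r$. We extend the de Rham differential $d$
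of $k$ to $\Lambda^\bullet$ by $d(\dlog t_i)=0$ and put
\[
d_\gamma\omega=d\omega+\dlog t^\gamma\wedge\omega .
\]

\begin{lemma}\label{rho}
Let $\gamma\in\N^d\setminus\{0\}$. There is a surjective homomorphism
\[
\rho_\gamma\colon\Lambda^{n-1}\longrightarrow U_\gamma/U_\gamma^+,\qquad
\bar a\dlog\mathbf{g}\longmapsto\{1+at^\gamma,\mathbf{g}\}.
\]
It vanishes on $d_\gamma\Lambda^{n-2}$.
\end{lemma}

\begin{proof}
The formula defines a surjective homomorphism
$k\otimes_\Z G^{\otimes(n-1)}\to U_\gamma/U_\gamma^+$, because $\bar a\mapsto 1+at^\gamma$ is
an isomorphism from $k$ onto $(1+t^\gamma R)/(1+t^\gamma\mm)$.

We now describe $\Lambda^{n-1}$ as a quotient of $k\otimes G^{\otimes(n-1)}$. Let
$Q\subset k\otimes G$ be the subgroup generated by the elements
\begin{enumerate}
\item $\bar a\otimes u$ with $\bar a\in k$ and $u\in 1+\mm$, and
\item $\sum_i\bar a_i\otimes a_i$ with $a_i\in R^\times$ and $\sum_i\bar a_i=0$.
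\end{enumerate}
This is a $k$-subspace, since for $b\in R^\times$ and $a_i$ as in (2) we have
$\sum_i\bar b\bar a_i\otimes a_i=\sum_i\bar b\bar a_i\otimes ba_i$. The rule
$\bar a\mapsto\bar a\otimes a$, $0\mapsto 0$ defines a derivation $k\to(k\otimes G)/Q$. It
follows that $\dlog$ induces an isomorphism $(k\otimes G)/Q\cong\Lambda^1$. Thus
$\Lambda^{n-1}$ is obtained from $k\otimes G^{\otimes(n-1)}$ by imposing the relations (1)
and (2) in each slot and by killing
\begin{enumerate}
\item[(3)] the tensors $\bar a\otimes g_1\otimes\dots\otimes g_{n-1}$ in which two of the
$g_i$ are equal.
\end{enumerate}
We check these relations in $U_\gamma/U_\gamma^+$, omitting the entries that are not
involved.

For (1), we may assume that $a$ is a unit. Put $x=at^\gamma\in G$ and $u=1+y$. The Steinberg
relations give $\{1+xu,-xu\}=0$ and $\{1+x,-x\}=0$. Since $1+xu=(1+x)(1+xy/(1+x))$, we obtain
\[
\{1+x,u\}=\{1+x,-xu\}=-\Bigl\{1+\frac{xy}{1+x},-xu\Bigr\}\in U_\gamma^+.
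\]
In particular, $\{1+x,-1\}\in U_\gamma^+$ for all $x\in t^\gamma R$. Indeed, $-1$ lies in
$1+\mm$ if $p=2$ and is a $p$-th power otherwise. As $\{g,g\}=\{-1,g\}$, this gives (3).

For (2), note that $\{1+a_it^\gamma,a_i\}=-\{1+a_it^\gamma,-t^\gamma\}$. Modulo $U_\gamma^+$,
the right hand side is additive in $\bar a_i$, so the sum over $i$ vanishes. Hence
$\rho_\gamma$ is well defined.

Finally, let $a\in R^\times$ and $x=at^\gamma$. Then
$d_\gamma(\bar a\dlog\mathbf{g})=\bar a\dlog x\wedge\dlog\mathbf{g}$. Its image is the class
of $\{1+x,x,\mathbf{g}\}=\{1+x,-1,\mathbf{g}\}$, which lies in $U_\gamma^+$.
\end{proof}

The next lemma shows that a closed form can be traded for terms with other exponents. The
position of these exponents will be essential.

\begin{lemma}\label{closed}
Suppose that $\xi\in U_\gamma$ represents $\rho_\gamma(\omega)$ and that $d_\gamma\omega=0$.
\begin{enumerate}
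\item If $\gamma\notin p\Z^d$, then $\xi\in U_\gamma^+$.
\item If $\gamma\in p\Z^d$, then $\xi\in U_\gamma^++U_{\gamma'}$, where
$\gamma'=\frac1p\gamma+\frac{p-1}{p}c\in\N^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), choose $i$ with $p\nmid\gamma_i$. Let $\iota$ be contraction with the linear
form on $\Lambda^1$ that takes the coefficient of $\dlog t_i$. Then
$\iota d_\gamma+d_\gamma\iota$ is multiplication by $\gamma_i$. So $\omega$ lies in the image
of $d_\gamma$, and $\rho_\gamma(\omega)=0$ by Lemma \ref{rho}.

In case (2), we have $d_\gamma=d$. By Cartier's theorem for the field $k$, the form $\omega$
is the sum of an exact form and of forms $\bar a^p\dlog\mathbf{g}$. The exact form is killed
by $\rho_\gamma$. The image of $\bar a^p\dlog\mathbf{g}$ is represented by
$\{1+x^p,\mathbf{g}\}$ with $x=at^{\gamma/p}\in\mm$. Now
\[
\frac{1+x^p}{(1+x)^p}\in 1+pxR\subset 1+t^{\gamma/p+(p-1)\varepsilon}R=1+t^{\gamma'}R.
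\]
As we work modulo $p$, it follows that $\{1+x^p,\mathbf{g}\}\in U_{\gamma'}$.
\end{proof}

Monomial valuations detect forms that are not closed.

\begin{lemma}\label{detect}
Let $w$ be a weight such that $j=w\cdot\gamma<w\cdot c$. Suppose that $\xi\in U_\gamma$
represents $\rho_\gamma(\omega)$ and maps into $U^{j+1}\kk_n(E_w)$. Then $d_\gamma\omega=0$.
\end{lemma}

\begin{proof}
Apply the constructions above to the valuation ring of $E_w$, with its single parameter
$\pi$. This gives spaces
$\Lambda_w^r=\Omega^r_\kappa\oplus\Omega_\kappa^{r-1}\wedge\dlog\pi$, a differential $d_j$
and a map
\[
\rho_j\colon\Lambda_w^{n-1}\to U^j\kk_n(E_w)/U^{j+1}\kk_n(E_w).
\]
We claim that $\ker(\rho_j)\subset\ker(d_j)$. Note that $0<j<v_w(\lambda^p)$. If $p\mid j$,
the claim is Theorem \ref{BK}(3). If $p\nmid j$, the formula
$d_j\beta=d\beta+j\dlog\pi\wedge\beta$ shows that every element of $\Lambda_w^{n-1}$ can be
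written as $\alpha+d_j\beta$ with $\alpha\in\Omega_\kappa^{n-1}$ and
$\beta\in\Omega_\kappa^{n-2}$. If this element lies in $\ker(\rho_j)$, then
$\rho_j(\alpha)=0$ by Lemma \ref{rho}, and so $\alpha=0$ by Theorem \ref{BK}(2). Since
$d_j^2=0$, the claim follows.

As $\kappa=k(\bar z_1,\dots,\bar z_{d-1})$, we have an identification
$\Lambda_w^\bullet=\kappa\otimes_k\Lambda^\bullet$ compatible with $\dlog$. Write
$t^\gamma=z\pi^j$, where $z$ is a Laurent monomial in $z_1,\dots,z_{d-1}$. The image of $\xi$
represents $\rho_j(\bar z\omega)$. By assumption this class is zero, so
\[
0=d_j(\bar z\omega)=\bar z\,d_\gamma\omega .
\]
Since $\Lambda^n$ injects into $\Lambda^n_w$, we get $d_\gamma\omega=0$.
\end{proof}

It remains to consider the exponent $c$ itself.

\begin{lemma}\label{top}
For every weight $w$, the map $U_c\to\kk_n(E_w)$ is injective.
\end{lemma}

\begin{proof}
The polynomial $h(T)=((1+\lambda T)^p-1)/\lambda^p$ has coefficients in $R$ and is congruent
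to $T^p-T$ modulo $\mm$. By Hensel's lemma, every element of $1+\lambda^p\mm$ is a $p$-th
power. Thus $U_c^+=0$. As $\lambda^p/t^c$ is a unit, Lemma \ref{rho} gives a surjection
\[
\rho\colon\Lambda^{n-1}\to U_c,\qquad
\bar a\dlog\mathbf{g}\longmapsto\{1+\lambda^pa,\mathbf{g}\}.
\]
It kills $(\bar a^p-\bar a)\dlog\mathbf{g}$, because $1+\lambda^ph(a)$ is a $p$-th power. It
also kills exact forms. Indeed, for $a\in R^\times$ we have
\[
\rho\bigl(d(\bar a\dlog\mathbf{g})\bigr)=\{1+\lambda^pa,a,\mathbf{g}\}
=\{1+\lambda^pa,\lambda^pa,\mathbf{g}\}=\{1+\lambda^pa,-1,\mathbf{g}\},
\]
and the last symbol is zero since $\dlog(-1)=0$.

Decompose $\Lambda^{n-1}=\bigoplus_I\Omega_k^{n-1-|I|}\wedge\dlog z_I$. With the notation of
the appendix, we see that $\rho$ induces a surjection
\[
\bigoplus_{|I|<n}\HH_p^{n-|I|}(k)\longrightarrow U_c .
\]
Its composite with the map to $\kk_n(E_w)$ is injective, by Theorem \ref{BK}(4) and repeated
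use of Lemma \ref{rational}(2). The lemma follows.
\end{proof}

\subsection{Descent along the Newton polyhedron}

We return to an arbitrary prime $\ell$ as in Section \ref{general}.

\begin{theorem}\label{local}
Suppose that $\xi\in S$ vanishes in $\kk_n(E_w)$ for every weight $w$. Then
$\xi\in U(\mm^N)$ for every $N\geq 1$.
\end{theorem}

\begin{proof}
By Lemma \ref{tame}, we have $\xi\in U(\mm)$. If $\ell\neq\chara(k)$, then $U(\mm)=0$ by
Hensel's lemma and we are done. So let $\ell=p=\chara(k)$. We may assume that $N>|c|$. Put
$N'=N|c|$ and
\[
\Delta=\conv\{c,N'e_1,\dots,N'e_d\}+\RR^d_{\geq 0},\qquad \Sigma_0=\Delta\cap\Z^d .
\]
The set $\Sigma_0$ does not contain $0$. It contains every $\gamma\in\N^d$ with
$|\gamma|\geq N'$, so its complement in $\N^d$ is finite.

Call a set $\Sigma$ \emph{admissible} if
\[
\Sigma_0\subset\Sigma\subset\N^d\setminus\{0\},\qquad \Sigma+\N^d\subset\Sigma,\qquad
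\Sigma=\conv(\Sigma)\cap\Z^d .
\]
Write $U_\Sigma=\sum_{\gamma\in\Sigma}U_\gamma$. The set $\N^d\setminus\{0\}$ is admissible,
and the corresponding group is $U(\mm)$. There are only finitely many admissible sets. So we
can choose an admissible $\Sigma$ that is minimal with the property $\xi\in U_\Sigma$.

We claim that $\Sigma=\Sigma_0$. Suppose not. The set $\conv(\Sigma)$ is a polyhedron with
recession cone $\RR^d_{\geq 0}$, and its vertices lie in $\Sigma$. Since it is not contained
in $\Delta$, it has a vertex $\gamma\notin\Sigma_0$. The inner normal cone at this vertex is
contained in $\RR^d_{\geq 0}$ and has nonempty interior. So there is a weight $w$ such that
\[
w\cdot\delta>j:=w\cdot\gamma\qquad\text{for all }\delta\in\Sigma':=\Sigma\setminus\{\gamma\}.
\]
The set $\Sigma'=\{\delta\in\Sigma\mid w\cdot\delta\geq j+1\}$ is again admissible. It
contains $c$, so $j<w\cdot c$. It also contains all $\gamma+e_i$, so
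$U_\gamma^+\subset U_{\Sigma'}$.

Write $\xi=\xi_\gamma+\xi'$ with $\xi_\gamma\in U_\gamma$ and $\xi'\in U_{\Sigma'}$. By Lemma
\ref{rho}, the element $\xi_\gamma$ represents $\rho_\gamma(\omega)$ for some $\omega$. Over
$E_w$, the class $\xi$ is zero and $\xi'$ lies in $U^{j+1}\kk_n(E_w)$. Hence $\xi_\gamma$
maps into $U^{j+1}\kk_n(E_w)$ as well, and Lemma \ref{detect} gives $d_\gamma\omega=0$.

We now apply Lemma \ref{closed}. If $\gamma\notin p\Z^d$, then
$\xi_\gamma\in U_\gamma^+\subset U_{\Sigma'}$. If $\gamma\in p\Z^d$, then $\gamma'$ is a
lattice point in the interior of the segment from $\gamma$ to $c$. By convexity it lies in
$\Sigma'$, and again $\xi_\gamma\in U_{\Sigma'}$. In both cases $\xi\in U_{\Sigma'}$, which
contradicts minimality. This proves the claim.

Next, we show that every $\gamma\in\Sigma_0$ satisfies $\gamma\in c+\N^d$ or
$|\gamma|\geq N$. By definition of $\Delta$, there are $\theta\in[0,1]$ and
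$\delta\in\RR^d_{\geq 0}$ with $|\delta|=N'$ such that $\gamma\geq(1-\theta)c+\theta\delta$
in each coordinate. If $\gamma\notin c+\N^d$, then $\gamma_i\leq c_i-1$ for some $i$. This
forces $\theta\geq 1/c_i\geq 1/|c|$, and therefore $|\gamma|\geq\theta N'\geq N$.

We can thus write $\xi=\xi_c+\xi''$ with $\xi_c\in U_c$ and $\xi''\in U(\mm^N)$. Take
$w=(1,\dots,1)$. Since $N>|c|=v_w(\lambda^p)$, the class $\xi''$ vanishes over $E_w$ by
Theorem \ref{BK}(4). So $\xi_c$ vanishes over $E_w$, and Lemma \ref{top} shows that
$\xi_c=0$.
\end{proof}

For the following consequence, the ring does not have to be henselian.

\begin{corollary}\label{rankone}
Let $R_0$ be a regular local ring with regular parameters $t_1,\dots,t_d$ and fraction field
$E_0$. Let $\ell$ be a prime that is a unit in $R_0[1/t_1\cdots t_d]$, and assume that
$\mu_\ell\subset E_0$. Let $\xi\in\kk_n(E_0)$ be a sum of symbols whose entries are units in
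$R_0[1/t_1\cdots t_d]$. Suppose that $\xi$ vanishes in the completion of $E_0$ at $v_w$ for
every weight $w$. Then $\xi$ vanishes over $\Frac(V^h)$ for every valuation ring $V$ of $E_0$
of rank one that dominates $R_0$.
\end{corollary}

\begin{proof}
Let $R=R_0^h$. The monomial valuations of $R$ extend those of $R_0$, so Theorem \ref{local}
applies to the image of $\xi$ in $\kk_n(E)$. The local homomorphism $R\to V^h$ induces an
embedding of $E=R\otimes_{R_0}E_0$ into $\Frac(V^h)$. Since $V$ has rank one and $\mm$ is
finitely generated, there is an $N$ such that $\mm^N$ maps into $\ell^2\mm_{V^h}$. By
Hensel's lemma, the elements of $1+\ell^2\mm_{V^h}$ are $\ell$-th powers. Hence $U(\mm^N)$
maps to zero in $\kk_n(\Frac(V^h))$, and so does $\xi$.
\end{proof}

\section{Local-Global Principles over Arithmetic Curves}\label{curves}

Let $B$ and $F$ be as in Section \ref{setting}. Both kinds of fields are treated together.

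\subsection{The local-global principle for Galois cohomology}

\begin{theorem}\label{main}
For every $n\geq 2$ and every $m$ invertible in $F$, the map
\[
\HH^n(F,\Z/m(n-1))\longrightarrow\prod_{v\in\Omega_F}\HH^n(F_v,\Z/m(n-1))
\]
is injective.
\end{theorem}

\begin{proof}
Write $m=m'm''$ and let $L$ be any extension of $F$. By the norm residue theorem, the map
$\HH^{n-1}(L,\Z/m(n-1))\to\HH^{n-1}(L,\Z/m''(n-1))$ is surjective. Hence the sequence
\begin{equation}\label{devissage}
0\to\HH^n(L,\Z/m'(n-1))\to\HH^n(L,\Z/m(n-1))\to\HH^n(L,\Z/m''(n-1))
\end{equation}
is exact. Applying this to $F$ and to all $F_v$, we reduce by induction to the case where
$m=\ell$ is prime. The extension $F(\mu_\ell)/F$ has degree prime to $\ell$, and its
divisorial valuations restrict to divisorial valuations of $F$. By restriction and
corestriction, we may thus assume that $\mu_\ell\subset F$. The choice of a primitive
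$\ell$-th root of unity then identifies $\HH^n(L,\Z/\ell(n-1))$ with $\kk_n(L)$, functorially
in the extension $L$ of $F$.

Let $\xi\in\kk_n(F)$ vanish over $F_v$ for all $v\in\Omega_F$. Write $\xi$ as a finite sum of
symbols. Choose a model $\XX$ on which the divisors of $\ell$ and of all the entries of these
symbols are supported on a divisor with strict normal crossings.

By Proposition \ref{allval}, it suffices to show that $\xi$ vanishes over $F_V^h$ for every
valuation ring $V$ with $B\subset V\neq F$. Such a ring has a center on $\XX$, by properness.
So it dominates a noetherian local ring of dimension at most two with fraction field $F$, and
its rank is at most two by Abhyankar's inequality. If $V'$ is the coarsening of $V$ of rank
one, then $F^h_{V'}$ embeds into $F^h_V$ over $F$. We may therefore assume that $V$ has rank
one. Let $P\in\XX$ be its center.

If $P$ has codimension one, then $V=\calO_{\XX,P}$ is divisorial. By assumption, $\xi$
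vanishes over the completion, and hence over the henselization.

Otherwise, $P$ has codimension two. By the choice of $\XX$, the ring $R_0=\calO_{\XX,P}$ has
regular parameters $t_1,t_2$ such that $\ell$ and all the entries of our symbols are units in
$R_0[1/t_1t_2]$. Each monomial valuation $v_w$ belongs to $\Omega_F$: it is defined by the
last exceptional curve in the sequence of point blow-ups prescribed by the Euclidean
algorithm for $(w_1,w_2)$. Thus Corollary \ref{rankone} applies and shows that $\xi$ vanishes
over $F^h_V$.
\end{proof}

\begin{corollary}\label{QZ}
If $\chara(F)=0$ and $n\geq 2$, then the map
\[
\HH^n(F,\Q/\Z(n-1))\longrightarrow\prod_{v\in\Omega_F}\HH^n(F_v,\Q/\Z(n-1))
\]
is injective.
\end{corollary}

\begin{proof}
By \eqref{devissage}, the group $\HH^n(L,\Q/\Z(n-1))$ is the union of its subgroups
$\HH^n(L,\Z/m(n-1))$, for every extension $L$ of $F$. Now apply Theorem \ref{main}.
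\end{proof}

\subsection{Local-global principles for quadratic forms and torsors}

Let $W(F)$ be the Witt ring of $F$ and $I(F)$ its fundamental ideal. In the next statement,
the residue characteristic is allowed to be $2$.

\begin{corollary}\label{witt}
If $\chara(F)\neq 2$, then $I^2(F)\to\prod_{v\in\Omega_F}W(F_v)$ is injective.
\end{corollary}

\begin{proof}
Let $q\in I^2(F)$ be nonzero. By the Arason-Pfister Hauptsatz \cite{AP}, there is an
$n\geq 2$ with $q\in I^n(F)\setminus I^{n+1}(F)$. By the Milnor conjecture \cite{OVV}, there
are functorial isomorphisms $I^n(L)/I^{n+1}(L)\cong\HH^n(L,\Z/2)$. Theorem \ref{main} with
$m=2$ shows that $q$ is nonzero over some $F_v$.
\end{proof}

\begin{corollary}\label{torsors}
Assume that $\chara(F)=0$. Let $H$ be one of the following groups over $F$:
\begin{itemize}
\item $\SL_1(D)$, where $D$ is a central simple algebra of squarefree index,
\item a quasi-split, simply connected, absolutely almost simple group of type $G_2$, $F_4$,
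$E_6$ or $E_7$.
\end{itemize}
Then every $H$-torsor that has a point over $F_v$ for all $v\in\Omega_F$ has a point over
$F$. In particular, an element of $F^\times$ that is a reduced norm from $D\otimes_FF_v$ for
all $v\in\Omega_F$ is a reduced norm from $D$.
\end{corollary}

\begin{proof}
The Rost invariant $\HH^1(F,H)\to\HH^3(F,\Q/\Z(2))$ commutes with field extensions. For the
groups listed it has trivial kernel, by \cite[Theorem 12.2]{MS} and \cite{Garibaldi}. By
Corollary \ref{QZ}, it vanishes on every torsor that is trivial over all $F_v$. The last
assertion follows from the description of $\HH^1(F,\SL_1(D))$ as $F^\times$ modulo reduced
norms.
\end{proof}

\appendix

\section{The Bloch-Kato Filtration}\label{appendix}

Let $\ell$ be a prime and write $\kk_r=K^M_r/\ell$. For a field $\kappa$ of characteristic
$p>0$ and $r\geq 1$, let $\HH^r_p(\kappa)$ be the quotient of $\Omega^{r-1}_\kappa$ by the
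subgroup generated by the exact forms and by the forms
\[
(a^p-a)\dlog b_1\wedge\dots\wedge\dlog b_{r-1}\qquad(a\in\kappa,\ b_i\in\kappa^\times).
\]
We put $\HH^0_p(\kappa)=0$ and $\Omega^r_\kappa=0$ for $r<0$.

Let $K$ be a field that is complete for a normalized discrete valuation $v$, with uniformizer
$\pi$ and residue field $\kappa$. For $j\geq 1$, let $U^j\kk_n(K)$ be the subgroup generated
by the symbols $\{1+x,y_2,\dots,y_n\}$ with $v(x)\geq j$ and $y_i\in K^\times$. If
$\ell=\chara(\kappa)$, there is a homomorphism
\[
\Omega^{n-1}_\kappa\oplus\Omega^{n-2}_\kappa\longrightarrow
\mathrm{gr}^j:=U^j\kk_n(K)/U^{j+1}\kk_n(K).
\]
For a sequence of units $\mathbf{b}$, it sends $(\bar a\dlog\bar{\mathbf{b}},0)$ to
$\{1+a\pi^j,\mathbf{b}\}$ and $(0,\bar a\dlog\bar{\mathbf{b}})$ to
$\{1+a\pi^j,\mathbf{b},\pi\}$. This is the map $\rho_j$ in the proof of Lemma \ref{detect}.

\begin{theorem}[{\cite[Section 2]{Milnor}, \cite[Theorem 2]{Kato82}, \cite[Section 5]{BK}}]
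\label{BK}
Let $n\geq 1$.
\begin{enumerate}
\item Lifting entries to units gives an isomorphism
\[
\kk_n(\kappa)\oplus\kk_{n-1}(\kappa)\to\kk_n(K)/U^1\kk_n(K),\qquad
(\alpha,\beta)\mapsto\tilde\alpha+\tilde\beta\cdot\{\pi\}.
\]
\end{enumerate}
Assume now that $\chara(K)=0$, that $\ell=p=\chara(\kappa)$ and that $K$ contains a primitive
$p$-th root of unity $\zeta$. Put $e'=p\,v(\zeta-1)$.
\begin{enumerate}
\item[(2)] If $0<j<e'$ and $p\nmid j$, then $\rho_j$ restricts to an isomorphism
$\Omega^{n-1}_\kappa\to\mathrm{gr}^j$.
\item[(3)] If $0<j<e'$ and $p\mid j$, then the kernel of $\rho_j$ consists of the pairs of
closed forms.
\item[(4)] We have $U^{e'+1}\kk_n(K)=0$. The formulas for $\rho_{e'}$, with $\pi^{e'}$
replaced by $(\zeta-1)^p$, induce an isomorphism
\[
\HH^n_p(\kappa)\oplus\HH^{n-1}_p(\kappa)\to U^{e'}\kk_n(K).
\]
\end{enumerate}
\end{theorem}

We also need two standard facts about rational function fields.

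\begin{lemma}\label{rational}
Let $\kappa$ be a field, let $z$ be an indeterminate and let $r\geq 1$.
\begin{enumerate}
\item The map $\kk_r(\kappa)\oplus\kk_{r-1}(\kappa)\to\kk_r(\kappa(z))$ given by
$(\alpha,\beta)\mapsto\alpha+\beta\cdot\{z\}$ is injective.
\item If $\chara(\kappa)=p$, the map
$\HH^r_p(\kappa)\oplus\HH_p^{r-1}(\kappa)\to\HH^r_p(\kappa(z))$ given by
$(\alpha,\beta)\mapsto\alpha+\beta\wedge\dlog z$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Theorem \ref{BK}(1) for the field $\kappa((z))$.

For (2), choose a $p$-basis of $\kappa$. Together with $z$, it is a $p$-basis of $\kappa(z)$.
The wedge products of the logarithmic differentials of its elements form a basis of
$\Omega^\bullet_{\kappa(z)}$. Expand the coefficients of a form as Laurent series in $z$ and
take their constant terms. This defines an additive retraction
\[
\Omega^{r-1}_{\kappa(z)}\to\Omega^{r-1}_\kappa\oplus\Omega^{r-2}_\kappa\wedge\dlog z .
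\]
It commutes with $d$ and with raising the coefficients to the $p$-th power. Modulo exact
forms, the latter operation is the inverse Cartier operator $C^{-1}$, and $\HH^r_p$ is the
cokernel of $C^{-1}-1\colon\Omega^{r-1}\to\Omega^{r-1}/d\Omega^{r-2}$. Hence the retraction
induces a left inverse to the map in (2).
\end{proof}

\end{document}
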